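\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\A}{\mathbb A}
\newcommand{\h}{\mathfrak h}
\newcommand{\G}{\mathcal G}
\newcommand{\R}{\mathcal R}
\newcommand{\ptl}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ves}{\varepsilon}
\newcommand{\vsi}{\varsigma}
\newcommand{\vac}{\mathbf 1}
\newcommand{\gl}{\widehat{gl}(\vec\ell,\A)}
\newcommand{\ho}{\hat o(\vec\ell,\A)}
\newcommand{\hsp}{\widehat{sp}(\vec\ell,\A)}
\newcommand{\Det}{\mathrm{Det}}
\newcommand{\psp}{\medskip}
\begin{document}

\begin{center}{\Large\bf Irreducible Modules of Simple Vertex Algebras over\\[2mm]
Differential Operators and of Free Field Orbifolds}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}{\large\bf Abstract}\end{center}

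{\small We study the simple vertex algebras attached to the centrally-extended classical Lie algebras over left ideals of the algebra of differential operators on the circle. At every integral level, we prove that all their irreducible graded modules occur in twisted modules of free fields. For the general linear family, we list the highest weight modules explicitly. In particular, we classify the irreducible graded modules of $W_{1+\infty,-N}$ for all $N$. The list conjectured by Adamovi\'c is incomplete when $N\geq2$, and its Zariski closure is the complete list. More generally, for any free field algebra $F$ and any reductive group $G$ of linear automorphisms, we prove that every irreducible graded $F^G$-module with finite-dimensional top level occurs in a twisted $F$-module.}

\section{Introduction}

The Lie algebra $W_{1+\infty}$ of differential operators on the circle gives a simple vertex algebra $W_{1+\infty,c}$ at each level $c$. Kac and Radul [KR1] classified the quasifinite highest weight modules of this Lie algebra. For a positive integer $N$, Frenkel, Kac, Radul and Wang [FKRW] determined which of them are modules of $W_{1+\infty,N}$. Much less is known about $W_{1+\infty,-N}$, which was realized by free bosons in [KR2]. Wang [W] classified its irreducible modules when $N=1$. Adamovi\'c [A] constructed a family with $2N$ parameters and conjectured that it is complete. Linshaw [L1] proved that the irreducible graded modules form a closed subvariety of $\C^{N^2+2N}$. Proch\'azka and Rap\v c\'ak [PR] studied related varieties of highest weights by free fields. Classical subalgebras and matrix versions of $W_{1+\infty}$ were treated in [KWY], [BKLY] and [L2].

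Xu [X] investigated three families of Lie algebras of matrix differential operators, which include these examples. His Theorem 1.2 gives sufficient conditions for certain highest weight modules of infinite matrices to be modules of the associated simple vertex algebras.

These simple vertex algebras are orbifolds of free fields. One expects that the irreducible modules of an orbifold occur in twisted modules [DVVV]. For a finite group, Dong, Ren and Xu [DRX] proved this when the orbifold is regular, and McRae [M] treated modules lying in a vertex tensor category. By Riesen [R], McRae's hypothesis holds for finite orbifolds of simple $C_2$-cofinite algebras of CFT type. For free fields, the statement was proved for the $\Z_2$-orbifolds of Heisenberg algebras by Dong and Nagatomo [DN], and of symplectic fermions by Abe [Ab].

In this paper, we prove the statement for all free field algebras and all reductive groups. We use it to pass from the constructions in [X] to classifications. We now describe the results in detail.

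We work over $\C$ and write $\N=\{0,1,2,\dots\}$. Brackets, locality and modules are understood in the super sense. Put $\A=\C[t,t^{-1}][\ptl_t]$, $D=t\ptl_t$ and $\la\mu\ra_r=\mu(\mu-1)\cdots(\mu-r+1)$. Let $\widehat{gl}(n,\A)=M_{n\times n}(\A)\oplus\C\kappa$ be the central extension whose cocycle on the pair $t^{m_1}\ptl_t^{r_1}E_{i,j}$, $t^{m_2}\ptl_t^{r_2}E_{k,l}$ is
\[(-1)^{r_1}\delta_{i,l}\delta_{j,k}\delta_{m_1+m_2,r_1+r_2}\,r_1!\,r_2!\binom{m_1}{r_1+r_2+1}.\]
For $\vec\ell\in\N^n$, set $\gl=\sum_{i,j}\A\ptl_t^{\ell_j}E_{i,j}+\C\kappa$. Next let $i^*=n+1-i$, and suppose $\ell_i=\ell_{i^*}\equiv\epsilon \pmod 2$ for all $i$. Consider the span of $\kappa$ and the elements
\[t^m\ptl_t^{r+\ell_j}E_{i,j}-(-1)^\epsilon\vsi_i\vsi_j(-\ptl_t)^rt^m\ptl_t^{\ell_i}E_{j^*,i^*},\qquad m\in\Z,\ r\in\N.\tag{1.1}\]
It is $\ho$ if all $\vsi_i=1$. It is $\hsp$ if $n$ is even, $\vsi_i=1$ for $i\le n/2$ and $\vsi_i=-1$ for $i>n/2$.

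Let $\G$ be one of these three Lie algebras. Denote by $\mathcal V_\chi(\G)$ its vacuum vertex algebra at level $\kappa=\chi$, and by $V_\chi(\G)$ the simple quotient. In the general linear case, the field $E_{i,j}(r,z)=\sum_mt^m\ptl_t^rE_{i,j}z^{-m-1}$ has weight $r+1$. In the other cases, the field formed from (1.1) has weight $r+1+(\ell_i+\ell_j)/2$. A module is {\it graded} if it has a compatible grading $M=\bigoplus_{k\in\N/2}M_k$ with $M_0\ne0$. The spaces $M_k$ may be infinite-dimensional.

We call $\chi\neq0$ {\it special} if $\chi\in\Z$ for $\gl$, and if $2\chi\in\Z$ for $\ho$ and $\hsp$. At the other nonzero levels, the vacuum module is already simple by [X, Theorem 1.1]. That theorem also asserts simplicity at half-integral levels, but these must be excepted for $\ho$ and $\hsp$ (cf. [KWY], [L2] for $n=1$). We attach a group or supergroup $G$ to each special level. For $\gl$, let $G=GL(|\chi|)$. In the other cases, put $\nu=-(-1)^\epsilon\vsi_1\vsi_n$ and $N_\chi=-2\nu\chi$, and let
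\[G=\begin{cases}O(N_\chi)&\text{if }N_\chi>0,\\ Sp(-N_\chi)&\text{if $N_\chi<0$ is even},\\ OSp(1|1-N_\chi)&\text{if $N_\chi<0$ is odd}.\end{cases}\]
The supergroup does not occur when $\chi\in\Z$.

Let $\h=\bigoplus_{\ell\in\N}\h_\ell$ be a finite-dimensional superspace. Suppose that it is an orthogonal sum for an even nondegenerate form with $(b,a)=(-1)^{\ell+1+|a||b|}(a,b)$ on $\h_\ell$. The {\it free field algebra} $F(\h)$ is freely generated by the fields $a(z)$, $a\in\h$, with
\[a(z)b(w)\sim(a,b)(z-w)^{-\ell-1}\qquad\text{for }a\in\h_\ell,\ b\in\h.\tag{1.2}\]
Heisenberg algebras, $\beta\gamma$-systems, free fermions, symplectic fermions and their tensor products are examples. Let $O(\h)$ be the group of even isometries preserving each $\h_\ell$. Twisted modules may involve logarithms, as in [B]. Our first main result is the following.\psp

{\bf Theorem 1.1}. {\it Let $\chi$ be special, so that $V_\chi(\G)\cong F^G$ for the free field algebra $F$ of Section 3. Let $M$ be an irreducible graded $V_\chi(\G)$-module. If $G$ is a supergroup, assume that all $M_k$ are finite-dimensional. Then $M$ is a submodule of an irreducible $g$-twisted $F$-module for some $g$ in the group underlying $G$.}\psp

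For $\gl$ the answer can be made explicit. A {\it highest weight vector} $v$ is killed by the elements $t^kf(D)E_{i,j}$ of $\gl$ with $k>0$, and by those with $k=0$ and $i>j$. It also satisfies
\[\kappa v=\chi v,\qquad \la D\ra_{\ell_i}e^{xD}E_{i,i}\,v=\Lambda_i(x)v\quad\text{with }\Lambda_i(x)\in\C[[x]].\]
Denote by $L(\Lambda,\chi)$ the irreducible module generated by such a vector. Every irreducible graded module has this form if $n=1$. By Lie's theorem, the same holds if $\vec\ell=\vec0$ and $\dim M_0<\infty$.\psp

{\bf Theorem 1.2}. {\it Let $\chi=\ves N$ with $\ves=\pm1$ and $N$ a positive integer. Then $L(\Lambda,\chi)$ is a $V_\chi(\gl)$-module if and only if
\[\Lambda_i(x)=f_i(x)+\ves\la\ptl_x\ra_{\ell_i}\,\frac{\sum_{j<i}\theta_j(x)+e^x\sum_{j\ge i}\theta_j(x)-N}{1-e^x},\qquad 1\le i\le n,\tag{1.3}\]
for data of the following kind. The $P_1,\dots,P_n$ are monic polynomials with $\sum_j\deg P_j=N$, and $\theta_j(x)=\sum e^{sx}$ is summed over the roots $s$ of $P_j$ with multiplicities. If $\chi<0$, then $f_i$ is any solution of $P_i(\ptl_x)f_i=0$. If $\chi>0$, then $f_i=0$.}\psp

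For $n=1$, $\ell_1=0$ and $\chi>0$, this is the classification in [FKRW]. For $\chi<0$, we state it in terms of the series $\Delta=-\Lambda_1$ used in [KR1] and [A].\psp

{\bf Corollary 1.3}. {\it The irreducible graded $W_{1+\infty,-N}$-modules are exactly the irreducible highest weight modules with
\[\Delta(x)=-\sum_{a=1}^N\frac{e^{s_ax}-1}{e^x-1}-f(x),\qquad s_a\in\C,\qquad\prod_{a=1}^N(\ptl_x-s_a)f=0.\tag{1.4}\]
They form an irreducible variety of dimension $2N$. Conjecture 5.1 of {\rm[A]}, which allows only $f=\sum_at_ae^{s_ax}$, is false for every $N\ge2$.}\psp

We also obtain the sharp form of [X, Theorem 1.2]. We use the notation of [X, (1.14)--(1.18)]. Thus $\mathcal M$ is the irreducible highest weight $\tilde{gl}(\infty)$-module with a finitely supported weight $\lambda$ of level $\chi$, and $Y^\iota_{\mathcal M}$ makes it an irreducible $\mathcal V_\chi(\G)$-module. For $l\in\Z+1/2$, put $m_l=\lambda(\mathcal E_{l,-l})$ if $l<0$, and $m_l=\lambda(\mathcal E_{l,-l})+\chi$ if $l>0$.\psp

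{\bf Corollary 1.4}. {\it Let $0\ne\chi\in\Z$. Assume $\iota\notin\Z$ if $\G=\gl$, and $\iota\notin\Z/2$ otherwise. For $\chi>0$, the module $(\mathcal M,Y^\iota_{\mathcal M})$ descends to $V_\chi(\G)$ if and only if $(m_l)$ is a nondecreasing sequence of integers. For $\chi<0$, it descends if and only if there is a set $\mathcal S\subset\Z+1/2$ with $|\chi|$ elements such that}
\[m_l=-|\{k\in\mathcal S\mid k<l\}|\qquad\text{\it for all }l\notin\mathcal S.\]

At positive levels, this says that condition (1.21) of [X] is necessary, so it cannot be weakened as claimed in [X, Theorem 6.6]. At negative levels, [X] requires $\mathcal S$ to be an interval at the origin and imposes integrality and sign conditions on $\mathcal S$. None of these is needed.

The method is not restricted to classical groups. In the next theorem, $\h_\ell$ has weight $(\ell+1)/2$.\psp

{\bf Theorem 1.5}. {\it Let $F=F(\h)$, and let $G$ be any reductive algebraic subgroup of $O(\h)$, possibly finite or disconnected. Every irreducible graded $F^G$-module $M$ with $\dim M_0<\infty$ is a submodule of an irreducible $g$-twisted $F$-module for some $g\in G$.}\psp

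Two points are left open. We do not know whether the finiteness assumptions in Theorem 1.5 and in the supergroup case of Theorem 1.1 can be removed. For $\ho$ and $\hsp$, we give no explicit list of highest weights beyond Corollary 1.4.

The plan of inducing a module and reading $g$ from the monodromy is familiar from [DL] and [M]. We carry it out by continuing a single bilocal field, so that no tensor category is needed. Our differential equations for this field follow the quasifiniteness argument of [KR1]. Lemma 4.2 is a weak form of the strong finite generation theorems in [L1], [L2] and [CL], for which we include a direct proof.

Section 2 gives a criterion for an irreducible module to lie in a twisted module. In Section 3, we realize $V_\chi(\G)$ as an orbifold. Section 4 verifies the criterion for graded modules and proves Theorems 1.1 and 1.5. Highest weights are computed in Section 5.

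\section{General Frames}

In this section, we characterize the irreducible modules of a free field orbifold that lie in twisted modules.

Let $F=F(\h)$, with vacuum $\vac$. The modes of the generators satisfy
\[[a_{(m)},b_{(k)}]=\binom m\ell\delta_{m+k,\ell-1}(a,b)\qquad\text{for }a\in\h_\ell,\tag{2.1}\]
and $F$ is the symmetric superalgebra on the $a_{(-k)}$ with $k\geq1$. By (2.1), $F$ is simple. Choose homogeneous bases $\{a^e\}$ and $\{a_e\}$ of $\h_\ell$ such that
\[\sum_ea^e\,(a_e,b)=b=\sum_e(b,a^e)\,a_e\qquad\text{for }b\in\h_\ell,\tag{2.2}\]
and put $\mathsf J_\ell(y)=\sum_eY(a^e,y)a_e$. We fix a vertex subalgebra $V\subset F$ with the following property.

\begin{itemize}
\item[(H)] The coefficients of all $\mathsf J_\ell(y)$ lie in $V$, and there is an even projection $\pi:F\to V$ commuting with translation and with $Y(u,z)$ for all $u\in V$.
\end{itemize}

\noindent If $G$ is reductive or equal to $OSp(1|2m)$, then its representations are completely reducible (cf. [DH] for the supergroup). In that case $V=F^G$ satisfies (H), the kernel of $\pi$ being the sum of the nontrivial isotypic components.

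For a superspace $W$, let $W\{z_1,\dots,z_r\}$ be the space of finite sums of series $z^\alpha(\log z)^mf$ with $\alpha\in\C^r$, $m\in\N^r$ and $f\in W[[z_1,\dots,z_r]]$. A {\it fraction} is an element of this space divided by a product of powers of the differences $z_i-z_j$. We use three expansions of a fraction:
\begin{itemize}
\item the {\it ordered expansion}, in the domain $|z_1|\gg\dots\gg|z_r|$;
\item the {\it Laurent expansion} in $y$ at $z_i=z_j+y$, where $\log z_i=\log z_j+\log(1+y/z_j)$;
\item the {\it diagonal expansion} at $z_i=z+y_i$, which lies in $W\{z\}[[y_1,\dots,y_r]][(y_i-y_j)^{-1}]$.
\end{itemize}
Each of them determines the fraction. For the last two, note that a numerator has finitely many terms in each total degree, and that the functions $z^\alpha(\log z)^m$ are linearly independent.

A {\it field} on $W$ is a linear map $W\to W\{z\}$. If $A_1,\dots,A_r$ are pairwise local fields, then $A_1(z_1)\cdots A_r(z_r)v$ is the ordered expansion of a fraction, denoted by $\R[A_1(z_1)\cdots A_r(z_r)]v$. The Laurent coefficients of $\R[A_1(z+y)A_2(z)]$ are fields local with all $A_i$. The monodromy $T$ sends $z^\alpha$ to $e^{2\pi\sqrt{-1}\alpha}z^\alpha$ and $\log z$ to $\log z+2\pi\sqrt{-1}$. It preserves locality.

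A {\it multivalued $F$-module} is a superspace $W$ with an even linear map $u\mapsto Y(u,z)$ from $F$ to pairwise local fields such that $Y(\vac,z)=\mathrm{Id}$ and
\[\R[Y(u,z+y)Y(u',z)]=Y(Y(u,y)u',z).\tag{2.3}\]
It is {\it $g$-twisted} if moreover $TY(u,z)=Y(gu,z)$. This is the definition in [B]. A $g$-twisted module is an untwisted module over any subalgebra fixed by $g$.

We shall use the following principle. Suppose that
\[(z-w)^k[A(z),B(w)]=0,\qquad B(w)v\in W\{w\},\]
and that $A(z)v$ lies in $W\{z\}$, or is zero. Then the same is true of $A(z)v'$ for every coefficient $v'$ of $B(w)v$. To see this, compare coefficients of $w$, starting from the lowest exponent in each class modulo $\Z$. We refer to this as {\it propagation}.

On a $V$-module $M$, define $J_\ell(z,w)=Y_M(\mathsf J_\ell(z-w),w)$, a Laurent series in $z-w$. On $F$, it is the expansion of $\sum_e\R[a^e(z)a_e(w)]$. For $u\in V$, choose $k$ with $x^ka(x)u\in F[[x]]$ for all $a\in\h$. The commutator formula gives
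\[(z-x)^k(w-x)^k[J_\ell(z,w),Y_M(u,x)]=0.\tag{2.4}\]
In the same way, $J_\ell(z,w)$ and $J_{\ell'}(z',w')$ commute after multiplication by a fixed power of $(z-z')(z-w')(w-z')(w-w')$.

We call $M$ {\it tame} if there is an integer $L$ such that, for all $\ell$ and all $v\in M$, the series $(z-w)^LJ_\ell(z,w)v$ is the Laurent expansion of an element of $M\{z,w\}$. By (2.4) and propagation, an irreducible module is tame as soon as one nonzero vector has this property.\psp

{\bf Proposition 2.1}. {\it Let $M$ be a tame $V$-module. For $u_1,\dots,u_r\in F$ and $v\in M$, there is a unique fraction $\Phi(u_1,z_1;\dots;u_r,z_r)v$ with diagonal expansion
\[Y_M\big(\pi\R[Y(u_1,y_1)\cdots Y(u_r,y_r)]\vac,\,z\big)v.\tag{2.5}\]
It can be written so that {\rm(a)} and {\rm(b)} hold, and it satisfies {\rm(c)}.

{\rm(a)} The exponent of $z_i-z_j$ in the denominator is bounded in terms of $u_i$ and $u_j$ alone.

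{\rm(b)} The numerator involves only $z_i^\alpha(\log z_i)^k$ with $\alpha\in\Sigma+\N$ and $k\le m$, where the finite set $\Sigma$ and the integer $m$ depend only on $u_i$ and $v$.

{\rm(c)} If $u_r\in V$, its expansion in the domain where $z_r$ is smallest is}
\[\Phi(u_1,z_1;\dots;u_{r-1},z_{r-1})Y_M(u_r,z_r)v.\]

{\it Proof}. Uniqueness is clear. For $u\in V$, consider
\[J_{\ell_1}(z_1,w_1)\cdots J_{\ell_r}(z_r,w_r)Y_M(u,x)v,\tag{2.6}\]
where each $(z-w)^LJ_\ell(z,w)$ is now regarded as a map $M\to M\{z,w\}$. The locality relations above hold for these maps, because Laurent expansion is injective. Hence a suitable product of differences times (2.6) is independent of the order of the factors. Each factor can be placed next to $v$. So (2.6) defines a fraction satisfying the bounds (a) and (b) in $z_1,\dots,z_r$. Apply associativity in $M$ to the coefficients of the $\mathsf J_{\ell_i}$. It shows that the diagonal expansion of this fraction is
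\[Y_M\big(\R[J_{\ell_1}(y_1,y_1')\cdots J_{\ell_r}(y_r,y_r')Y(u,y)]\vac,\,z\big)v.\tag{2.7}\]

Suppose first that each $u_i$ is a homogeneous element $b_i\in\h_{\ell_i}$. Put
\[b=(b_1)_{(-1)}(b_2)_{(-2)}\cdots(b_r)_{(-r)}\vac,\qquad u=\pi(b).\]
By (H), the state in (2.7) is the image under $\pi$ of the same expression with $b$ in place of $u$. For $i=1,\dots,r$ in turn, take the coefficient of $(w_i-x)^{-i-\ell_i}$ in the Laurent expansion at $w_i=x$. In (2.7), this replaces $J_{\ell_i}(y_i,y_i')$ by $\sum_ea^e(y_i)$ and applies the mode $(a_e)_{(i+\ell_i-1)}$ to the state inserted at $y$. By (2.1), this mode contracts only with $(b_i)_{(-i)}$, with the nonzero factor $\binom{i+\ell_i-1}{\ell_i}(a_e,b_i)$. By (2.2), we end with a fraction $f$ in $z_1,\dots,z_r,x$ whose diagonal expansion is a nonzero multiple of (2.5). These operations differentiate only in the $w_i$, so the bounds are preserved.

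Since (2.5) does not involve $y$, we have $\ptl_xf=0$. Expanding in powers of $x$, we see that $f$ is a fraction in $z_1,\dots,z_r$ alone. Write $f=f_1/(Q\prod_i(x-z_i)^k)$, where $Q$ is the part of the denominator involving only the $z_i-z_j$. Then $Qf$ is the coefficient of $x^{rk}$ in $f_1$. Thus (a) and (b) hold for $f$.

For general $u_i$, we use induction on the number of modes needed to obtain $u_i$ from $\vac$. If $u_i=\vac$, we omit it. For $a\in\h$, the fraction $\Phi(\dots;a_{(k)}u,z;\dots)v$ is the coefficient of $y^{-k-1}$ in $\Phi(\dots;a,z+y;u,z;\dots)v$. By (a), the number of derivatives involved is bounded in terms of $a$, $u$ and $k$. Hence (a) and (b) persist.

To prove (c), repeat the construction for $u_1,\dots,u_{r-1}$ with the extra factor $Y_M(u_r,z_r)$ placed next to $v$ in (2.6). By (H), the result has diagonal expansion (2.5). All the steps commute with expansion in $z_r$.\hfill$\Box$\psp

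{\bf Theorem 2.2}. {\it An irreducible $V$-module $M$ is tame if and only if it is a submodule of an irreducible $g$-twisted $F$-module for some $g\in O(\h)$ fixing $V$ pointwise.}\psp

{\it Proof}. On a twisted module $W$, the series $J_\ell(z,w)v$ is the expansion of $\sum_e\R[a^e(z)a_e(w)]v$. If $v\in M$, this fraction vanishes in $W/M$, because its expansion does. So $M$ is tame. Conversely, assume that $M$ is tame.

{\it Step 1: a multivalued module containing $M$}. Let $\mathcal T$ be the free associative superalgebra on symbols $u_{\alpha,m}$, linear in $u\in F$, with $\alpha\in\C$ and $m\in\N$. Put $Y(u,z)=\sum u_{\alpha,m}z^\alpha(\log z)^m$. Define a linear map $\rho:\mathcal T\otimes M\to M$ by requiring that $\rho(1\otimes v)=v$ and that $\rho(Y(u_1,z_1)\cdots Y(u_r,z_r)\otimes v)$ is the ordered expansion of $\Phi(u_1,z_1;\dots;u_r,z_r)v$. Set
\[\tilde M=(\mathcal T\otimes M)/\{\xi\mid\rho(\mathcal T\xi)=0\}.\]
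This is a $\mathcal T$-module, and $M$ embeds in it.

By uniqueness, $\Phi$ is supersymmetric in the pairs $(u_i,z_i)$. Together with (a), this shows that the series $Y(u,z)$ are pairwise local on $\tilde M$. By (b), we have $Y(u,z)v\in\tilde M\{z\}$ for $v\in M$. By propagation, all $Y(u,z)$ are fields on $\tilde M$. Uniqueness also shows that the Laurent expansion of $\Phi(\dots;u,z+y;u',z;\dots)$ is $\Phi(\dots;Y(u,y)u',z;\dots)$, and that an entry $\vac$ can be omitted. Therefore $\tilde M$ is a multivalued $F$-module. By (c), we have $Y(u,z)v=Y_M(u,z)v$ for $u\in V$ and $v\in M$.

Any nonzero homogeneous vector of $M$ generates $\tilde M$. So $\tilde M$ has an irreducible quotient $W$. The image of $M$ generates $W$, and thus $M$ embeds in $W$. Note that $W$ has countable dimension. For $u\in V$, the field $TY(u,z)-Y(u,z)$ kills $M$. By propagation,
\[TY(u,z)=Y(u,z)\quad\text{on }W\qquad\text{for }u\in V.\tag{2.8}\]

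{\it Step 2: the monodromy}. Write $\tilde a(z)=Ta(z)$ for $a\in\h$. The fields $\tilde a(z)$ also satisfy (1.2). Apply (2.8) to the coefficients of $\mathsf J_\ell$. Since Laurent expansion is injective, we get
\[\sum_e\R[a^e(z)a_e(w)]=\sum_e\R[\tilde a^e(z)\tilde a_e(w)].\tag{2.9}\]
For $b,c\in\h_\ell$, let $\gamma(b,c;z)$ be the coefficient of $y^{-\ell-1}$ in $\R[b(z+y)\tilde c(z)]$. Multiply (2.9) by $b(x)$ on the left and by $\tilde c(x')$ on the right. Then take the coefficient of $(x-z)^{-\ell-1}(w-x')^{-\ell-1}$. We obtain
\[\sum_e(b,a^e)\,\gamma(a_e,c;x')=\sum_e\gamma(b,a^e;z)\,(a_e,c).\]
By (2.2), this reads $\gamma(b,c;x')=\gamma(b,c;z)$. Hence $\gamma(b,c;z)$ is a constant operator $\gamma(b,c)$. It is local with every $Y(u,w)$ and with itself, so it supercommutes with them. If it is even, it is a scalar by Schur's lemma. If it is odd, its square is zero, and so it vanishes on the irreducible module $W$.

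Now multiply (2.9) by $\tilde c(x')$ only, and take the coefficient of $(w-x')^{-\ell-1}$. This gives
\[\tilde c(z)=(gc)(z),\qquad\text{where }gc=\sum_ea^e\,\gamma(a_e,c).\]
The map $g$ is even and preserves $\h_\ell$. It is an isometry, because the fields $\tilde c(z)$ satisfy (1.2). By (2.3), we have $TY(u,z)=Y(gu,z)$ for all $u\in F$. Since $F$ is simple, $Y$ is injective. So (2.8) shows that $g$ fixes $V$.\hfill$\Box$\psp

Not every irreducible module is tame. On a Whittaker module of the Heisenberg algebra $W_{1+\infty,1}$, the series $J_0(z,w)v$ involves $\exp(c/w-c/z)$ with $c\neq0$.

\section{Vacuum Representations of $\gl$, $\ho$ and $\hsp$}

In this section, we identify $V_\chi(\G)$ with an orbifold at each special level. Realizations of this kind are due to [FKRW], [KR2], [KWY] and [X].

On any restricted $\widehat{gl}(n,\A)$-module of level $\chi$, set
\[K_{i,j}(z,w)=\sum_{r\ge0}\frac{(w-z)^r}{r!}E_{i,j}(r,z)+\frac{\chi\delta_{i,j}}{z-w}.\]
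The generating fields of $\gl$ and their derivatives are encoded by
\[J_{i,j}(z,w)=\ptl_w^{\ell_j}K_{i,j}(z,w).\tag{3.1}\]
By (1.1), those of $\ho$ and $\hsp$ are encoded by
\[J_{i,j}(z,w)=\vsi_j\ptl_w^{\ell_j}K_{i,j^*}(z,w)+\nu\vsi_i\ptl_z^{\ell_i}K_{j,i^*}(w,z).\tag{3.2}\]

Let $\chi=\ves N$ be a nonzero integer. Take free fields $\psi_i^a$ and $\psi^*_{i,a}$ for $1\le i\le n$ and $1\le a\le N$. They are odd if $\ves=1$ and even if $\ves=-1$, and
\[\psi^*_{j,b}(w)\psi_i^a(z)\sim\frac{\delta_{i,j}\delta_{a,b}}{w-z}.\]
By Wick's theorem, $K_{i,j}\mapsto\sum_a\psi_i^a(z)\psi^*_{j,a}(w)$ defines a representation of level $\chi$ (cf. [X, Section 6]). Let $F$ be the free field algebra generated by the $\psi_i^a$ and the $\varphi_{i,a}=\ptl^{\ell_i}\psi^*_{i,a}$. Then $\mathcal V_\chi(\gl)$ maps to $F^{GL(N)}$.

For $\ho$ and $\hsp$, we use the same $F$. Put $\phi_i^a=\psi_i^a$ and $\phi_{i,a}=\vsi_i\varphi_{i^*,a}$. These fields span $\h=U\otimes E$, where $U=\C^n$ carries the index $i$ and $E=\C^N\oplus\C^N$. The form on $\h$ is the product of a form on $U$ and a form on $E$ of symmetry sign $-\ves\nu$. The series (3.2) becomes
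\[\sum_a\big(\phi_i^a(z)\phi_{j,a}(w)-\ves\nu\,\phi_{i,a}(z)\phi_j^a(w)\big),\]
which is the quadratic $G$-invariant attached to $(i,j)$.

We now regard $U$ as even if $\nu=1$ and as odd if $\nu=-1$. Then $E$ is a superspace with a supersymmetric form, and its superdimension is $N_\chi$. By Wick's theorem, the operator products of the quadratic invariants depend on $E$ only through the scalar terms, which are proportional to the superdimension. The scalar terms for $\G$ are proportional to $\chi$. So the same construction works for half-integral $\chi$, with $E=\C^{N_\chi|0}$ or $E=\C^{1|1-N_\chi}$. In all cases we obtain a graded homomorphism $\mathcal V_\chi(\G)\to F^G$.\psp

{\bf Proposition 3.1}. {\it This homomorphism induces $V_\chi(\G)\cong F^G$. An element of $O(\h)$ fixing $F^G$ pointwise belongs to $G$. The last statement also holds for any reductive subgroup $G$ of any $O(\h)$.}\psp

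{\it Proof}. Filter $F$ by the number of generators. By the first fundamental theorem of invariant theory (cf. [DLZ] for $OSp$), the invariants of the associated graded algebra are generated by the quadratic ones. Hence the homomorphism is onto.

Let $0\ne u\in F^G$. Since $F$ is simple, it is spanned by the vectors $b_{(k)}u$ with $b\in F$ [LL, Proposition 4.5.6]. We have $\pi(b_{(k)}u)=\pi(b)_{(k)}u$, so $u$ generates $F^G$. Thus $F^G$ is simple.

The map $b_1\otimes\dots\otimes b_r\mapsto(b_1)_{(-1)}\cdots(b_r)_{(-r)}\vac$ embeds $\h^{\otimes r}$ in $F$. So an element $g$ fixing $F^G$ fixes all the tensor invariants of $G$. A reductive group is the stabilizer of its tensor invariants [D, Proposition 3.1], and hence $g\in G$. For $OSp$, the form identifies the quadratic invariants with $\mathrm{End}(U)\otimes1$. Then $g$ commutes with these operators, so it comes from an even isometry of $E$.\hfill$\Box$

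\section{Graded Modules of the Simple Vertex Algebras}

In this section, we show that the graded modules in Theorems 1.1 and 1.5 are tame.

In the first two lemmas, we assume $\h=\h_\ell\neq0$ and write $J=J_\ell$. We let $M$ be a module of the subalgebra generated by the coefficients of $\mathsf J_\ell$. Substitute $z=te^{x/2}$ and $w=te^{-x/2}$, and write
\[(zw)^{(\ell+1)/2}J(z,w)=\sum_{d\in\Z}B_d(x)t^d.\]
The operator $B_d(x)$ raises degrees by $d$. It is a power series in $x$, apart from a scalar polar part when $d=0$. The symmetry of the form gives $B_d(-x)=(-1)^{\ell+1}B_d(x)$. For $f\in\C[s]$, let $B_d[f]$ be the constant term of $f(\ptl_x)B_d(x)$. It depends only on the component of $f$ in
\[\mathcal P=\{f\in\C[s]\mid f(-s)=(-1)^{\ell+1}f(s)\}.\]

Write $b(z)=\sum_\beta b_\beta z^{\beta-(\ell+1)/2}$ for $b\in\h$, and put $q(s)=\binom{s+(\ell-1)/2}{\ell}$. Then $q(-s)=(-1)^\ell q(s)$. On $F$, the operator $B_k[f]$ equals $\sum_e\sum_{\alpha+\beta=k}f(\frac{\alpha-\beta}2):\!a^e_\alpha a_{e,\beta}\!:$ up to a scalar. So (2.1) gives
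\[[B_k[f],b_\beta]=2f(\beta+k/2)\,q(\beta)\,b_{\beta+k}\qquad\text{for }f\in\mathcal P.\tag{4.1}\]
Applying this to the two factors of $J$, we find
\[[B_k[f],B_d(x)]=2\sum_\pm q\Big(\frac d2\pm\ptl_x\Big)f\Big(\frac{d+k}2\pm\ptl_x\Big)e^{\mp kx/2}B_{d+k}(x).\tag{4.2}\]
In particular, for $f,h\in\mathcal P$ and $d+k\ne0$,
\[[B_k[f],B_d[h]]=4B_{d+k}\Big[h\Big(s-\frac k2\Big)\,q\Big(s+\frac{d-k}2\Big)\,f\Big(s+\frac d2\Big)\Big].\tag{4.3}\]
The Lie algebra spanned by the identity and the modes of $J$ acts faithfully on $F$. So (4.2) and (4.3) hold on every $M$. Since $fq$ is odd, (4.2) shows that the $B_0[f]$ commute with each other.\psp

{\bf Lemma 4.1}. {\it Let $\Omega\subset M$ be a subspace that is stable under all $B_0[f]$ and is killed by $B_d(x)$ for $d<0$. Suppose that $B_1[p]\Omega=0$ for some nonzero $p\in\mathcal P$. Then $(z-w)^{\ell+1}J(z,w)v\in M\{z,w\}$ for all $v\in\Omega$.}\psp

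{\it Proof}. By (4.3) with $k=0$, the space $\{h\in\mathcal P\mid B_1[h]\Omega=0\}$ is stable under multiplication by
\[(fq)(s+1/2)-(fq)(s-1/2),\qquad f\in\mathcal P.\]
These polynomials generate a subalgebra of finite codimension in $\C[s^2]$. Such a subalgebra contains a nonzero ideal. After replacing $p$ by a multiple, we may therefore assume that $B_1[pf]\Omega=0$ for all $f\in\C[s]$.

For $d\geq1$, set
\[p_d(s)=\prod_{j=0}^{d-1}p\Big(s+\frac{d-1}2-j\Big)\prod_{j=1}^{d-1}q\Big(s+\frac d2-j\Big).\]
This polynomial is even or odd. We claim that $B_d[p_df]\Omega=0$ for all $f\in\C[s]$. Assume this for $d$. Take $f$ even and $h$ with $p_dh\in\mathcal P$. By (4.3), the operator
\[[B_1[pf],B_d[p_dh]]=4B_{d+1}[p_{d+1}(s)\,h(s-1/2)\,f(s+d/2)]\]
kills $\Omega$. The polynomials $(s-1/2)^2$ and $(s+d/2)^2$ generate $\C[s]$. So $B_{d+1}[f']\Omega=0$ whenever $(s-1/2)p_{d+1}$ divides $f'$. By the symmetry $s\mapsto-s$, the same is true when $(s+1/2)p_{d+1}$ divides $f'$. The claim follows.

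Thus $p_d(\ptl_x)B_d(x)v=0$. It follows that $t^dB_d(x)v$ is a finite sum of vectors times the functions
\[t^de^{sx}x^m=z^{d/2+s}w^{d/2-s}(\log z-\log w)^m,\]
where $p_d(s)=0$ and $m<\deg p+\ell$. The exponents $d/2\pm s$ lie in $\Sigma+\N$ for a finite set $\Sigma$ independent of $d$. Hence $\sum_{d>0}t^dB_d(x)v\in M\{z,w\}$.

It remains to treat $d=0$. We have $[B_1[p],B_{-1}(x)]v=0$. By (4.2), this says
\[p(\ptl_x)\big(q(\ptl_x-1/2)e^{-x/2}-q(\ptl_x+1/2)e^{x/2}\big)B_0(x)v=0.\]
Note that $q(s-1/2)/q(s+1/2)=(s-\ell/2)/(s+\ell/2)$. Put $\sigma=e^{x/2}-e^{-x/2}$. Then some nonzero operator with constant coefficients kills
\[\big((\ptl_x-\ell/2)e^{-x/2}-(\ptl_x+\ell/2)e^{x/2}\big)B_0(x)v=-\sigma^{-\ell}\,\ptl_x\big(\sigma^{\ell+1}B_0(x)v\big).\]
So $\sigma^{\ell+1}B_0(x)v$ is a finite sum of vectors times functions $x^me^{sx}$. Since $z-w=t\sigma$, the lemma follows.\hfill$\Box$\psp

{\bf Lemma 4.2}. {\it Suppose that $\h=\h_\ell$ is purely even or purely odd. Let $v\in M$ be killed by $B_d(x)$ for $d<0$, and let it be an eigenvector of all $B_0[f]$. Then $B_1[p]v=0$ for some nonzero $p\in\mathcal P$.}\psp

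{\it Proof}. By Section 3 with $n=1$, the modes of $J$ represent $\mathfrak k=\hat o((\ell),\A)$ at some level $\chi$. Moreover, $J$ is a nonzero multiple of
\[\ptl_w^\ell K(z,w)+(-1)^{\ell+1}\ptl_z^\ell K(w,z).\]
Put $r=\dim\h+1$. For $\tau\in S_r$, let $e(\tau)$ be the sign of $\tau$ if $\h$ is even, and $1$ if $\h$ is odd. Consider
\[\Theta=\sum_{\tau\in S_r}e(\tau)\,\R\big[J(z_1,w_{\tau1})\cdots J(z_r,w_{\tau r})\big].\]
On $F$, this antisymmetrizes $r$ basis vectors of $\h$, so it vanishes. Hence the coefficients of the series $\Theta\vac$, formed in $\mathcal V_\chi(\mathfrak k)$, act as zero on $M$. The fields of these coefficients make up the diagonal expansion of $\Theta$ on any restricted $\mathfrak k$-module of level $\chi$.

Suppose that the lemma fails. Let $Z$ be the Verma module of $\mathfrak k$ with the highest weight of $v$, and denote its generator also by $v$. The map $Z\to M$ is injective in degree one. So the degree one part of the diagonal expansion of $\Theta$ kills $v$ in $Z$. It therefore kills every highest weight vector of the same weight.

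For $s\in\C$, let $Z_s$ be the level zero vacuum module of $\widehat{gl}(1,\A)$, twisted by $\ptl_t\mapsto\ptl_t+s/t$. This twist replaces $K(z,w)$ by $(w/z)^sK(z,w)$. The vector $v\otimes\vac\in Z\otimes Z_s$ is a highest weight vector of the same weight as $v$. Hence the coefficient of $v\otimes t^{-1}\vac$ in $\Theta(v\otimes\vac)$ is zero for all $s$.

On the tensor product, each $J$ is a sum of two terms, one for each factor. So this coefficient is a finite sum of the functions
\[s^k\prod_iz_i^{\alpha_is}w_i^{\beta_is},\qquad\alpha_i,\beta_i\in\{0,\pm1\},\]
multiplied by series independent of $s$. Take the diagonal expansion at $z=1$. The functions $s^ke^{sQ}$, for distinct pairs of an integer $k$ and a power series $Q$ without constant term, are linearly independent over the fraction field of the power series ring. So each term vanishes separately. The term with $s^{r\ell}\prod_i(w_i/z_i)^s$ shows that the coefficient of $t^{-1}\vac$ vanishes in
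\[\Theta_r=\sum_{\tau\in S_r}e(\tau)\,\R\big[K(z_1,w_{\tau1})\cdots K(z_r,w_{\tau r})\big]\vac,\]
computed in the untwisted vacuum module of level zero.

At level zero, $K(z_r,w_r)$ has no pole. The product $K(z_i,w_r)K(z_r,w_j)$ has residue $K(z_i,w_j)$ at $w_r=z_r$. Thus the residue of $\Theta_r$ at $w_r=z_r$ is $\pm(r-1)\Theta_{r-1}$. By iteration, the coefficient of $t^{-1}\vac$ in $\Theta_1=K(z_1,w_1)\vac$ vanishes. But this coefficient is $1$, a contradiction.\hfill$\Box$\psp

{\it Proof of Theorem 1.5}. Split each $\h_\ell$ into its even and odd parts. The series $\mathsf J$ of each part has coefficients in $F^G$. The operators $B_0[f]$ of all these parts commute, so they have a common eigenvector $v\in M_0$. Apply Lemma 4.2, and then Lemma 4.1 with $\Omega=\C v$, to each part. It follows that $M$ is tame. Now use Theorem 2.2 and Proposition 3.1.\hfill$\Box$\psp

{\it Proof of Theorem 1.1}. Write $B^\ell_d$ for the operators attached to $\h_\ell\ne0$. By Theorem 2.2, Proposition 3.1 and Lemma 4.1, it suffices to find, for each $\ell$, a nonzero $B_1^\ell[p]$ that kills $M_0$. This is clear if $M_0$ and $M_1$ are finite-dimensional. So we may assume that $G$ is a group. Then $\h$ is purely even or purely odd.

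Let $L=\max_i\ell_i$. For $\gl$, let $\h'$ be the span of the $\psi_i^a$ and the $\ptl^{L-\ell_i}\varphi_{i,a}$. In the other cases, let $\h'=\sum_\ell\ptl^{(L-\ell)/2}\h_\ell$. The space $\h'$ is $G$-stable and generates a free field algebra with $\h'=\h'_L$. Denote its operators by $B'_d$, and its polynomial $q$ by $q'$. These operators come from $\G$.

Let $\G_0$ be the degree zero part of $\G$. For a generator $b$ with corresponding element $b'\in\h'$, relabel the modes of $b$ so that $b'_\beta$ is a multiple of $b_\beta$. By (4.1),
\[[B_0'[f],b_\beta]=2(fq')(\beta)\,b_\beta\]
for almost all $\beta$. It holds for all $\beta$, since the commutator is a polynomial in $\beta$ times $b_\beta$. The elements of $\G_0$ act on $F$ as sums of terms $:\!b_\beta c_{-\beta}\!:$ and scalars. Since $fq'$ is odd, $B'_0[f]$ is central in $\G_0$. The $\G_0$-module $M_0$ is irreducible and has countable dimension. So every $B'_0[f]$ acts on $M_0$ as a scalar.

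Apply Lemma 4.2 to the vector $(v)_{v\in M_0}$ in the module $\bigoplus_k\prod_{v\in M_0}M_k$. We get a nonzero element $X=B'_1[p]$ that kills $M_0$. Then $[\G_0,X]$ also kills $M_0$.

For $\ho$ and $\hsp$, we have $X=\sum_\ell B_1^\ell[p_\ell]$ with every summand nonzero. By (4.3), $[B_0^\ell[f],X]$ is an element of the required kind for a suitable $f$.

For $\gl$, we have $X=t^{-1}h(D)\sum_iE_{i,i}$ with $h\neq0$. Put $I_\ell=\sum_{\ell_i=\ell}E_{i,i}$. The brackets
\[[f(D)I_\ell,X]=t^{-1}\big(f(D-1)-f(D)\big)h(D)I_\ell,\qquad f\in\la D\ra_\ell\,\C[D],\]
form a subspace of finite codimension in $t^{-1}\C[D]I_\ell$. It has nonzero intersection with the infinite-dimensional subspace of the elements $B_1^\ell[p]$.\hfill$\Box$

\section{Highest Weight Modules Related to General Linear Algebras}

In this section, we compute the highest weights that occur in twisted modules, and prove Theorem 1.2 and its corollaries.

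Let $\G=\gl$ and $\chi=\ves N$. Put $w=ze^x$. Since $t^r\ptl_t^r=\la D\ra_r$, formula (3.1) becomes
\[zw^{\ell_j}J_{i,j}(z,w)=\sum_{k\in\Z}z^{-k}\,t^k\la D\ra_{\ell_j}e^{xD}E_{i,j}+\delta_{i,j}\la\ptl_x\ra_{\ell_j}\frac\chi{1-e^x}.\tag{5.1}\]

Let $W$ be a $g$-twisted $F$-module with $g\in GL(N)$. Regard $\psi_i=(\psi_i^a)_a$ as a row and $\varphi_i=(\varphi_{i,a})_a$ as a column. Decompose $\C^N=\bigoplus_{\Gamma\in\C/\Z}E_\Gamma$ so that the monodromy of $\varphi_i$ on $E_\Gamma$ is $e^{2\pi\sqrt{-1}(\alpha+S)}$, with $\alpha\in\Gamma$ and $S$ nilpotent. Then
\[\psi_i(z)=\sum_{\alpha\in\C}\xi_{\alpha,i}\,z^{-\alpha-S-1},\qquad\varphi_i(w)=\sum_{\alpha\in\C}w^{\alpha+S-\ell_i}\,\eta_{\alpha,i}.\]
Here $\xi_{\alpha,i}$ is a row and $\eta_{\alpha,i}$ is a column of operators, both indexed by a basis of $E_{\alpha+\Z}$. By the commutator formula [B, Section 5], the only nonzero brackets between their entries are
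\[[\eta_p^a,\xi_{p,b}]=c_p(S)^a_b,\qquad\text{where }c_p(s)=\la\alpha+s\ra_{\ell_i}\text{ for }p=(\alpha,i).\tag{5.2}\]
Conversely, operators satisfying (5.2) for which $\psi_i$ and $\varphi_i$ are fields define a twisted module [B, Sections 3 and 4]. The ordered expansion of (5.1) on $W$ is
\[\sum_{k\in\Z}z^{-k}\sum_{\beta}e^{\beta x}\,\xi_{\beta+k,i}\,e^{xS}\,\eta_{\beta,j}.\tag{5.3}\]

Order each set $\Gamma\times\{1,\dots,n\}$ lexicographically. A fraction is determined by either of its expansions. So (5.1) and (5.3) show that a highest weight vector $v\in W$ satisfies
\[\xi_pf(S)\eta_q\,v=0\quad\text{for }p>q,\qquad\xi_pf(S)\eta_p\,v=\mu_p(f)v\tag{5.4}\]
for all $f\in\C[s]$, where the $\mu_p$ are linear functionals. Moreover, $\eta_pv=0$ for $p\ll0$ and $\xi_pv=0$ for $p\gg0$. The next lemma is a form of the Capelli identity.\psp

{\bf Lemma 5.1}. {\it Fix $\Gamma$, and let $v\neq0$ satisfy these conditions. There are integers $r_p\ge0$, indexed by $\Gamma\times\{1,\dots,n\}$ and with sum $\dim E_\Gamma$, such that the functionals
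\[\bar\mu_p(f)=\mu_p(f)-\ves\,c_p(0)f(0)\sum_{q<p}r_q\]
have the following property. If $\ves=1$, then $\bar\mu_p=0$. If $\ves=-1$, then $r_p$ is the least integer for which $\bar\mu_p$ vanishes on $s^{r_p}\C[s]$.}\psp

{\it Proof}. Put $N'=\dim E_\Gamma$. We have $\mu_p=0$ for $p\ll0$. For $p\gg0$, formula (5.2) gives $\mu_p(f)=\ves N'c_p(0)f(0)$, and $c_p(0)\ne0$.

{\it Case $\ves=1$}. Suppose $c_p(0)\ne0$, and put $\eta_p'=c_p(S)^{-1}\eta_p$. The entries of $\xi_p$ and $\eta_p'$ generate a Clifford algebra. The map $X\mapsto\xi_pX\eta'_p$ is the action of $gl(N')$ on a sum of exterior algebras. So nilpotent matrices act nilpotently, and $\mu_p(f)=m_pc_p(0)f(0)$ for an integer $m_p$. For two such indices $p>q$, the operators $\xi_p\eta'_q$ and $\xi_q\eta'_p$ generate a locally finite action of $sl(2)$. The first operator kills $v$, so $m_p\ge m_q$.

Suppose $c_p(0)=0$. Choose a basis with $S^a_b=0$ unless $a<b$. Give $\xi_{p,b}$ degree $b$ and $\eta_p^a$ degree $-a$. Every monomial of $\xi_pf(S)\eta_p$ has degree at most $0$. A nonzero contraction in (5.2) shortens a word by two letters and lowers its degree. Any word reduces to words with at most $2N'$ letters, and their degrees are bounded below. So $\xi_pf(S)\eta_p$ is nilpotent, and $\mu_p=0$.

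Now extend $(m_p)$ to a nondecreasing sequence of integers over all indices. Take $r_p=m_{p+1}-m_p$, where $p+1$ is the successor of $p$.

{\it Case $\ves=-1$}. Define $r_p$ recursively by the stated property, starting from $r_p=0$ for $p\ll0$. It suffices to show that the partial sums of the $r_p$ are at most $N'$. Indeed, then $\bar\mu_p=0$ for $p\gg0$, and the value of $\mu_p$ forces the sum to be $N'$.

For rows $\xi^{(1)},\dots,\xi^{(R)}$ and columns $\eta^{(1)},\dots,\eta^{(R)}$, put
\[\Det=\sum_{\tau\in S_R}\mathrm{sgn}(\tau)\sum_{a_1,\dots,a_R}\xi^{(1)}_{a_1}\cdots\xi^{(R)}_{a_R}\,(\eta^{(\tau1)})^{a_1}\cdots(\eta^{(\tau R)})^{a_R}.\]
It vanishes when $R>N'$. For each $q<p$ in increasing order, take $r_q$ rows $\xi_qf_{q,a}(S)$ and $r_q$ columns $h_{q,b}(S)\eta_q$. Follow them by any number $r$ of such rows and columns of index $p$. We claim that
\[\Det\,v=\prod_{q\le p}\det\big(\bar\mu_q(f_{q,a}h_{q,b})\big)_{a,b}\;v.\tag{5.5}\]

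We use induction on $R$. By lowering $p$, we may assume $r>0$. Write $\xi^{(R)}=\xi_pf(S)$, and write $\eta^{(l)}=h_l(S)\eta_p$ for the columns of index $p$. Expand along the last row and move $\xi^{(R)}$ to the right by (5.2). We get
\[\Det=\sum_l(-1)^{R-l}\,\Det_l\cdot(\xi^{(R)}\eta^{(l)})+\sum_{l\text{ of index }p}\ \sum_{k\ne l}(-1)^{R-l}\,\Det_{l,k}.\]
Here $\Det_l$ omits the last row and the $l$th column, and $\Det_{l,k}$ is obtained from $\Det_l$ by replacing $\eta^{(k)}$ with $(fh_lc_p)(S)\eta^{(k)}$.

Apply this to $v$. By (5.4), only the $l$ of index $p$ contribute to the first sum, each with the factor $\mu_p(fh_l)$. In the second sum, the terms $(l,k)$ and $(k,l)$ cancel when both have index $p$. Now let $q<p$. By induction, $\Det_l\,v$ is an alternating $r_q$-linear function of the $h_{q,b}$ in the $r_q$-dimensional space $\C[s]/(s^{r_q})$. So summing $\Det_{l,k}\,v$ over the $k$ of index $q$ multiplies $\Det_l\,v$ by the trace of $fh_lc_p$ on this space. The trace is $r_q(fh_lc_p)(0)$. Therefore
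\[\Det\,v=\sum_{l\text{ of index }p}(-1)^{R-l}\,\bar\mu_p(fh_l)\,\Det_l\,v,\]
which proves (5.5).

Finally, take $r=r_p$ and $f_{q,a}=h_{q,a}=s^a$ for $0\le a<r_q$. The $q$th factor in (5.5) is $\pm\bar\mu_q(s^{r_q-1})^{r_q}$ when $r_q>0$. It is nonzero by the minimality of $r_q$. Hence $\sum_{q\le p}r_q\le N'$.\hfill$\Box$\psp

{\it Proof of Theorem 1.2}. Suppose that $L(\Lambda,\chi)$ is a $V_\chi(\G)$-module. By Theorem 1.1, it lies in a twisted module. Apply Lemma 5.1 to each $\Gamma$, and put
\[P_j(s)=\prod_\alpha(s-\alpha)^{r_{\alpha,j}},\qquad f_i(x)=\sum_\alpha e^{\alpha x}\,\bar\mu_{\alpha,i}(e^{xs}).\]
Then $\sum_j\deg P_j=N$ and $P_i(\ptl_x)f_i=0$. Also $f_i=0$ if $\ves=1$. By (5.1) and (5.3),
\[\Lambda_i(x)+\la\ptl_x\ra_{\ell_i}\frac{\chi}{1-e^x}=f_i(x)+\ves\sum_{\beta,j}r_{\beta,j}\sum_{(\alpha,i)>(\beta,j)}\la\alpha\ra_{\ell_i}e^{\alpha x},\]
where the last sum is read as the ordered expansion of a fraction. It runs over $\alpha\in\beta+\N$ if $j<i$, and over $\alpha\in\beta+1+\N$ if $j\ge i$. Summing the geometric series gives (1.3).

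For the converse, first let $N=1$ and $P_j(s)=s-\beta$ with $\beta\notin\Z$. Put $p_0=(\beta,j)$. Take $S=0$, and take a nonzero module of (5.2) generated by a vector $v$ with
\[\eta_pv=0\ \text{ for }p<p_0,\qquad\xi_pv=0\ \text{ for }p>p_0,\qquad\xi_{p_0}\eta_{p_0}v=cv.\]
Here $c\in\C$ is arbitrary if $\ves=-1$, and $c=0$ if $\ves=1$. Then $v$ is a highest weight vector of weight (1.3) with $f_j=ce^{\beta x}$.

We have $V_{\ves N}(\G)\subset V_\ves(\G)^{\otimes N}$, and highest weights add under tensor products. So $L(\Lambda,\chi)$ is a $V_\chi(\G)$-module whenever the $N$ roots in (1.3) are distinct and nonintegral.

Fix the degrees of the $P_i$. The coefficients of (1.3) are polynomials in the coefficients of the $P_i$ and the initial values $f_i^{(k)}(0)$ with $k<\deg P_i$. On the other hand, $L(\Lambda,\chi)$ is a $V_\chi(\G)$-module exactly when the coefficient of $v$ in $X\,Y(u,z)\,X'v$ vanishes for all $X,X'\in U(\G)$ and all $u$ in the maximal ideal of $\mathcal V_\chi(\G)$. These are polynomial conditions on the coefficients of $\Lambda$. They hold on a Zariski dense set of parameters, and hence for all parameters.\hfill$\Box$\psp

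{\it Proof of Corollary 1.3}. Take $n=1$, $\ell_1=0$ and $f=f_1+\theta_1$ in Theorem 1.2. This gives (1.4). The parameter space is $\C^{2N}$, so the variety is irreducible. For $f=\sum_at_ae^{s_ax}$, we have
\[(e^x-1)\Delta(x)=N-\sum_a\big((1-t_a)e^{s_ax}+t_ae^{(s_a+1)x}\big).\tag{5.6}\]
Generic pairs $(s_a,t_a)$ are recovered from (5.6) up to order, so the dimension is $2N$.

If $N\ge2$, we may take all $s_a=0$ and $f=-x$. Then $\Delta(x)=x$. The function $x(e^x-1)$ is not of the form (5.6), so this module is missing from the list in [A].\hfill$\Box$\psp

{\it Proof of Corollary 1.4}. By [X, (2.36) and (2.37)], on $\mathcal M$ we have the ordered expansion
\[K_{i,j}(z,w)=\sum_{k,k'\in\Z}e_{l,l'}\,z^{-\iota-k-1}w^{\iota+k'},\qquad l=kn+i-\tfrac12,\quad l'=k'n+j-\tfrac12.\tag{5.7}\]
Here $e_{l,l'}=\mathcal E_{l,-l'}$, except that $\chi$ is added when $l=l'>0$. So $\mathcal M$ is tame. Its highest weight vector $v$ satisfies $e_{l,l'}v=0$ for $l>l'$, and $e_{l,l}v=m_lv$. We identify $l$ with the index $p=(\iota+k,i)$.

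Suppose that the stated condition holds. Put $r_l=m_{l+1}-m_l$ if $\chi>0$, and let $r_l$ be the indicator function of $\mathcal S$ if $\chi<0$. The computation in the proof of Theorem 1.2 shows that the weight of $v$ has the form (1.3). So $\mathcal M$ is a $V_\chi(\gl)$-module. By Section 3, the other two simple vertex algebras are subalgebras of $V_\chi(\gl)$.

Conversely, suppose that $\mathcal M$ descends to $V_\chi(\G)$. By Theorem 2.2, it lies in a $g$-twisted module with $g\in G$. Put $\Gamma=\iota+\Z$. For $\ho$ and $\hsp$, we have $\Gamma\ne-\Gamma$, so the generalized eigenspaces of $g$ belonging to $\pm\Gamma$ are isotropic and dual to each other. By Witt's theorem, we may conjugate $g$ so that they are dual coordinate subspaces of $\C^N\oplus\C^N$. In this case we keep only the terms of (3.2) whose exponent of $w$ lies in $\Gamma$.

In all three cases, comparison with (5.7) gives (5.4) for this $\Gamma$, with $\mu_p(f)=m_lc_p(0)f(0)$. Moreover, $c_p(0)\ne0$, since $\iota\notin\Z$. Large values of $l$ show that $\dim E_\Gamma=|\chi|$. Now apply Lemma 5.1. If $\chi>0$, it gives $m_l=\sum_{q<p}r_q$. If $\chi<0$, it gives $r_p\le1$, with $r_p=0$ exactly when $m_l=-\sum_{q<p}r_q$. We then take $\mathcal S=\{l\mid r_l=1\}$.\hfill$\Box$

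\section*{References}

\begin{description}
\item[{[Ab]}] T. Abe, A $\Z_2$-orbifold model of the symplectic fermionic vertex operator superalgebra, {\it Math. Z.} {\bf 255} (2007), 755--792.

\item[{[A]}] D. Adamovi\'c, Representations of the vertex algebra $W_{1+\infty}$ with a negative integer central charge, {\it Commun. Algebra} {\bf 29} (2001), 3153--3166.

\item[{[B]}] B. Bakalov, Twisted logarithmic modules of vertex algebras, {\it Commun. Math. Phys.} {\bf 345} (2016), 355--383.

\item[{[BKLY]}] C. Boyallian, V. Kac, J. Liberati and C. Yan, Quasifinite highest weight modules over the Lie algebra of matrix differential operators on the circle, {\it J. Math. Phys.} {\bf 39} (1998), 2910--2928.

\item[{[CL]}] T. Creutzig and A. Linshaw, Trialities of $\mathcal W$-algebras, {\it Camb. J. Math.} {\bf 10} (2022), 69--194.

\item[{[D]}] P. Deligne, Hodge cycles on abelian varieties, in {\it Lecture Notes in Math.} {\bf 900}, Springer, 1982.

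\item[{[DLZ]}] P. Deligne, G. Lehrer and R. Zhang, The first fundamental theorem of invariant theory for the orthosymplectic super group, {\it Adv. Math.} {\bf 327} (2018), 4--24.

\item[{[DVVV]}] R. Dijkgraaf, C. Vafa, E. Verlinde and H. Verlinde, The operator algebra of orbifold models, {\it Commun. Math. Phys.} {\bf 123} (1989), 485--526.

\item[{[DH]}] D. Djokovi\'c and G. Hochschild, Semisimplicity of 2-graded Lie algebras II, {\it Illinois J. Math.} {\bf 20} (1976), 134--143.

\item[{[DL]}] C. Dong and Z. Lin, Induced modules for vertex operator algebras, {\it Commun. Math. Phys.} {\bf 179} (1996), 157--183.

\item[{[DN]}] C. Dong and K. Nagatomo, Classification of irreducible modules for the vertex operator algebra $M(1)^+$, I and II, {\it J. Algebra} {\bf 216} (1999), 384--404, and {\bf 240} (2001), 289--325.

\item[{[DRX]}] C. Dong, L. Ren and F. Xu, On orbifold theory, {\it Adv. Math.} {\bf 321} (2017), 1--30.

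\item[{[FKRW]}] E. Frenkel, V. Kac, A. Radul and W. Wang, $\mathcal W_{1+\infty}$ and $\mathcal W(gl_N)$ with central charge $N$, {\it Commun. Math. Phys.} {\bf 170} (1995), 337--357.

\item[{[KR1]}] V. Kac and A. Radul, Quasifinite highest weight modules over the Lie algebra of differential operators on the circle, {\it Commun. Math. Phys.} {\bf 157} (1993), 429--457.

\item[{[KR2]}] V. Kac and A. Radul, Representation theory of the vertex algebra $W_{1+\infty}$, {\it Transform. Groups} {\bf 1} (1996), 41--70.

\item[{[KWY]}] V. Kac, W. Wang and C. Yan, Quasifinite representations of classical Lie subalgebras of $W_{1+\infty}$, {\it Adv. Math.} {\bf 139} (1998), 56--140.

\item[{[LL]}] J. Lepowsky and H. Li, {\it Introduction to Vertex Operator Algebras and Their Representations}, Birkh\"auser, 2004.

\item[{[L1]}] A. Linshaw, Invariant theory and the $\mathcal W_{1+\infty}$ algebra with negative integral central charge, {\it J. Eur. Math. Soc.} {\bf 13} (2011), 1737--1768.

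\item[{[L2]}] A. Linshaw, The structure of the Kac-Wang-Yan algebra, arXiv:1205.4469.

\item[{[M]}] R. McRae, Twisted modules and $G$-equivariantization in logarithmic conformal field theory, arXiv:1910.13226.

\item[{[PR]}] T. Proch\'azka and M. Rap\v c\'ak, $\mathcal W$-algebra modules, free fields, and Gukov-Witten defects, arXiv:1808.08837.

\item[{[R]}] A. Riesen, Associated varieties of finite-group orbifolds, arXiv:2611.03611.

\item[{[W]}] W. Wang, Classification of irreducible modules of $\mathcal W_3$ algebra with $c=-2$, {\it Commun. Math. Phys.} {\bf 195} (1998), 113--128.

\item[{[X]}] X. Xu, Representations of centrally-extended Lie algebras over differential operators and vertex algebras, arXiv:math/0411146.
\end{description}

\end{document}
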